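\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\sE}{{\cal E}}
\newcommand{\sF}{{\cal F}}
\newcommand{\sG}{{\cal G}}
\newcommand{\sK}{{\cal K}}
\newcommand{\HH}{{\sf H}}
\newcommand{\II}{{\sf I}}
\newcommand{\bsq}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\Large\bf Ternary Digits of $\lambda 2^n$: Counting Bounds and Exceptional Sets}\\[1.5\baselineskip]
(Claude. Autonomous unpublished manuscript)\\[1.5\baselineskip]
{\bf ABSTRACT}
\end{center}
Erd\H{o}s conjectured that only finitely many powers of $2$ have no ternary digit $2$. Lagarias extended the problem to the sequences $\lambda2^n$, with $\lambda$ real or $3$-adic. We show that for every nonzero $3$-adic integer $\lambda$, in particular for $\lambda=1$, the digit $2$ is missing for $O(X^{0.5355})$ exponents $n\le X$. The previous exponent for $\lambda=1$, due to Yu, was $0.6051$. For the sequences $\lfloor\lambda2^n\rfloor$ with $\lambda>0$ real, we lower Lagarias's exponent from $0.9725$ to $0.624$. We also prove his two conjectures that the real and $3$-adic exceptional sets have Hausdorff dimension zero. For this we show that, for multiplicatively independent $p$ and $q$, the images under $\times q^n$ of an ergodic $\times p$-invariant measure of positive entropy converge to Lebesgue measure along the full sequence.

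\section{Introduction}

The only known powers of $2$ with no ternary digit $2$ are $1$, $4$ and $256$, and Erd\H{o}s \cite{Er} conjectured that there are no others. Let $N_1(X)$ count such powers $2^n$ with $1\le n\le X$, and set
$$\alpha=\log_32\approx0.63093.$$
Narkiewicz \cite{Na} proved in 1980 that $N_1(X)\ll X^\alpha$. This exponent was lowered only recently, by Yu \cite{Yu}, who obtained $(2\alpha+1)/(5-2\alpha)\approx0.6051$ by Fourier analysis. Yu also reports that more involved arguments give larger savings, but does not state them.

Lagarias \cite{La} viewed the powers of $2$ as one orbit of the doubling map, acting either on $\RR$ or on the $3$-adic integers $\ZZ_3$. He bounded the number of terms omitting the digit $2$ in every nonzero orbit. He also conjectured that the orbits with infinitely many such terms form a set of dimension zero. We improve his counting bound in both settings and prove the conjecture in both settings.

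\subsection{Truncated Real Dynamical System: Results}

For real $\lambda>0$ let $N_\lambda(X)$ be the number of $1\le n\le X$ for which the ternary expansion of $\lfloor\lambda2^n\rfloor$ omits the digit $2$. By \cite[Theorem 1.1]{La}, $N_\lambda(X)\le25X^{0.9725}$ for large $X$. We bring the exponent below $\alpha$.

\begin{theorem}\label{real}
For each $\lambda>0$ we have $N_\lambda(X)\ll_\lambda X^{0.624}$.
\end{theorem}

\subsection{$3$-Adic Dynamical System: Results}

For $\lambda\in\ZZ_3$ let $\tilde N_\lambda(X)$ be the number of $1\le n\le X$ for which the $3$-adic expansion of $\lambda2^n$ omits the digit $2$. By \cite[Theorem 1.4]{La}, $\tilde N_\lambda(X)\le2X^\alpha$ if $\lambda\ne0$.

\begin{theorem}\label{adic}
Let
$$\beta=\frac{\log8}{\log(243/5)}\approx0.53544.$$
For each $\epsilon>0$ we have $\tilde N_\lambda(X)\ll_\epsilon X^{\beta+\epsilon}$, uniformly for nonzero $\lambda\in\ZZ_3$. In particular $N_1(X)\ll_\epsilon X^{\beta+\epsilon}$.
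\end{theorem}

By the uniformity in $\lambda$, the same bound holds for any $X$ consecutive exponents.

\subsection{Exceptional Sets: Results}

Let $\sE(\RR_+)$ and $\sE(\ZZ_3)$ be the sets of $\lambda$, in $\RR_+$ and $\ZZ_3$ respectively, for which the full expansion of $\lambda2^n$ omits the digit $2$ for infinitely many $n$. Conjectures A and B of \cite{La} say that these sets have Hausdorff dimension zero. Abram, Bolshakov and Lagarias \cite{ABL} proved $\dim_H\sE(\ZZ_3)\le\log_3\frac{1+\sqrt5}2\approx0.438$.

\begin{theorem}\label{exc}
The sets $\sE(\RR_+)$ and $\sE(\ZZ_3)$ have packing dimension zero, hence Hausdorff dimension zero. This remains true when the digit $2$ is replaced by any finite block of ternary digits.
\end{theorem}

We deduce this from a result on the maps $T_p(x)=px$ of $\RR/\ZZ$.

\begin{theorem}\label{meas}
Let $p,q\ge2$ be multiplicatively independent integers. Let $\mu$ be a $T_p$-invariant ergodic probability measure of positive entropy. Then $T_q^n\mu$ converges weakly to Lebesgue measure as $n\to\infty$.
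\end{theorem}

Furstenberg conjectured this convergence for all non-atomic invariant measures; see Lyons \cite{Ly}, who proved it for Bernoulli measures. Badea and Grivaux \cite{BG} disproved the general conjecture. Under the hypotheses of Theorem~\ref{meas}, Johnson and Rudolph \cite{JR} obtained convergence along a set of $n$ of density one, and raised the possibility of eliminating the exceptional $n$.

\subsection{Slices of $3$-Adic Cantor Sets: Results}

Theorem~\ref{adic} rests on a bound for intersections of a Cantor set with lines. Let $D\subset\ZZ^{d+1}$ be a nonempty set of vectors that are distinct modulo $3$. For a word $z=z_0\cdots z_{n-1}\in D^n$ put $\langle z\rangle=\sum3^iz_i$. For $u\in\ZZ_3^d$ put
$$P_u(y_0,\dots,y_d)=(y_1-u_1y_0,\dots,y_d-u_dy_0),$$
$$M_n(u)=\max_{\phi\in\ZZ_3^d}\#\{z\in D^n:\ P_u\langle z\rangle\equiv\phi\ (\bmod\ 3^n)\}.$$
Call $u$ {\em Diophantine} if there is a $\kappa$ with $|a_0+a_1u_1+\dots+a_du_d|_3\gg\|a\|^{-\kappa}$ for all nonzero $a\in\ZZ^{d+1}$.

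\begin{theorem}\label{slice}
If $u$ is Diophantine, then
$$\lim_{n\to\infty}\frac1n\log_3M_n(u)\le\max(0,\ \log_3|D|-d).$$
\end{theorem}

For products of Cantor sets in the real plane, a bound of this form is due to Shmerkin \cite{Sh}.

\subsection{Contents and Notation}

Theorem~\ref{real} is proved in \S2. In \S3 we derive Theorem~\ref{adic} from Theorem~\ref{slice}, which is proved in \S4. Theorems~\ref{exc} and \ref{meas} are proved in \S5, which is independent of \S\S2--4. In \S6 we say what remains open.

We write $e(x)=e^{2\pi ix}$ and $\hat\mu(\xi)=\int e(\xi x)\,d\mu(x)$. The symbol $\|\cdot\|$ denotes the distance to $\ZZ$ for a real number, and the maximum norm for an integer vector. We let $C_j$ be the set of the $2^j$ integers in $[0,3^j)$ with no ternary digit $2$.

\section{Real Dynamical System: Proofs}

Let $K=\{1+\sum_{i\ge1}d_i3^{-i}:d_i\in\{0,1\}\}$ and $\sK=\log_3K\subset\RR/\ZZ$. Let $\nu$ be the measure on $\sK$ obtained by taking the $d_i$ independent and uniform. Counting ternary intervals gives two facts, for $0<s\le1$ and $1\le Y\ll1/s$.

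\begin{itemize}
\item[(K1)] An arc of radius $s$ centered on $\sK$ has $\nu$-measure $\gg s^\alpha$.
\item[(K2)] An $s$-separated set in an interval of length $O(Ys)$ has $O(Y^\alpha)$ points within $O(s)$ of $K$. The same holds for $\sK$.
\end{itemize}

The first lemma adds an average over frequencies to the $L^2$ argument for Fourier decay used by Banaji and Yu \cite{BY} and by Yu \cite{Yu}.

\begin{lemma}\label{sieve}
Let $j\ge1$ and $1\le H\le3^j$. If $\Xi\subset[9^{j-1},9^j)$ is a $9^j/H$-separated set of integers, then
$$\sum_{\xi\in\Xi}|\hat\nu(\xi)|\ll H^{(1+\alpha)/2}\,(3/4)^{j/2}.$$
\end{lemma}

\paragraph{Proof.}
Write a random point of $K$ as $x+y$, with $x=1+\sum_{i\le j}d_i3^{-i}$ and $y=9^{-j}(m+t)$, where $m\in C_j$ and $0\le t\le\frac12$. Then $x,m,t$ are independent. With $\rho=\xi/(9^j\ln3)$ we have
$$\xi\log_3(x+y)=\xi\log_3x+\frac{m\rho}x+\Phi,\qquad
\Phi=\frac{\rho t}x+\rho\sum_{k\ge2}\frac{(-1)^{k-1}(3^jy)^k}{k\,3^{j(k-2)}x^k}.$$
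Here $\Phi$ is a power series in the variables $\rho,1/x,t,3^jy\in[0,1]$, and its coefficients have absolute sum less than $2$. So $e(\Phi)$ is such a series with absolute sum at most $e^{4\pi}$. Each monomial is a function of $(\xi,x)$ times a function of $(m,t)$. It therefore suffices to bound
\begin{equation}\label{bil}
4^{-j}\sum_{\xi,x}\Big|\sum_{m\in C_j}b_m\,e(m\rho/x)\Big|
\end{equation}
for arbitrary $|b_m|\le1$.

All the points $\rho/x$ lie in $[\frac1{15},1)$. Suppose $\rho/x$ is within $3^{-j}$ of a given $\theta$ in this interval. Then $\rho/\theta$ is within $O(1/H)$ of $K$. By (K2) this allows $O(H^\alpha)$ values of $\xi$, and each allows $O(1)$ values of $x$. So the points split into $O(H^\alpha)$ families that are $3^{-j}$-separated modulo $1$. By Cauchy--Schwarz and the large sieve inequality, \eqref{bil} is
$$\ll4^{-j}(H2^j)^{1/2}(H^\alpha3^j2^j)^{1/2},$$
as required.\bsq

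\begin{lemma}\label{orbit}
Let $\eta=(2\alpha-1)/3\approx0.08729$. Let $q$ be the denominator of a continued fraction convergent of $\alpha$, and let $1\le H\le q^\eta$. Then, uniformly in $w\in\RR$,
$$\#\{0\le n<q:\ {\rm dist}(w+n\alpha,\sK)\le2/(qH)\}\ll q^\alpha H^{\alpha-1}.$$
\end{lemma}

\paragraph{Proof.}
We may assume $q$ is large. Let $R=\lfloor qH/8\rfloor$, and let $F(x)=\sum_{|\xi|<R}(1-|\xi|/R)e(\xi x)$ be the Fej\'er kernel. By (K1), $(F*\nu)(w+n\alpha)\gg(qH)^{1-\alpha}$ for each $n$ being counted. The function $V(t)=(\sin(\pi t)/\pi t)^2$ has Fourier transform supported in $[-1,1]$. By positivity and Poisson summation, the count is
$$\ll(qH)^{\alpha-1}\sum_{n\in\ZZ}V\Big(\frac n{4q}\Big)(F*\nu)(w+n\alpha)
\ll q^\alpha H^{\alpha-1}\Big(1+\sum_{\xi\in\Xi}|\hat\nu(\xi)|\Big),$$
where $\Xi=\{1\le\xi<R:\|\xi\alpha\|<1/(4q)\}$.

Since $\|\xi\alpha\|>1/(2q)$ for $0<\xi<q$, the set $\Xi\cup\{0\}$ is $q$-separated. If $\Xi$ meets $[9^{j-1},9^j)$, then $1<9^j/q\le\min(2H,3^j)$. Lemma~\ref{sieve} now gives, summing over these $j$,
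$$\sum_{\xi\in\Xi}|\hat\nu(\xi)|\ll\sum_j\Big(\frac{9^j}q\Big)^{\frac{1+\alpha}2}9^{-3\eta j/4}
=q^{-3\eta/4}\sum_j\Big(\frac{9^j}q\Big)^{3/4}\ll(Hq^{-\eta})^{3/4}\le1.$$
This proves the lemma.\bsq

\paragraph{Proof of Theorem~\ref{real}.}
Let $X$ be large and $w=\log_3\lambda$. If $\lfloor\lambda2^n\rfloor$ is positive and omits the digit $2$, then $w+n\alpha$ is within $3/(\lambda2^n)$ of $\sK$. After discarding $O_\lambda(\log X)$ values of $n$, it suffices to count the $n\le X$ with
\begin{equation}\label{near}
{\rm dist}(w+n\alpha,\sK)\le X^{-5}.
\end{equation}
Let $q\le X<q'$ be consecutive convergent denominators of $\alpha$, so that $1/(2q')<\|q\alpha\|<1/q'$. By the theorem of Wu and Wang \cite{WW}, we have $|a\ln2+b\ln3|\ge\max(|a|,|b|)^{-4.2}$ for integers $a,b$ with $\max(|a|,|b|)$ large. (Their exponent is $4.1163051+\epsilon$.) Hence $q'\ll q^{4.2}$.

{\em Case 1: $q'\le X^{1.02}$.} Apply Lemma~\ref{orbit} to $q'$, with $H=(q')^\eta$. Since $\alpha-(1-\alpha)\eta<0.599$, the count is $\ll(q')^{0.599}\le X^{0.611}$.

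{\em Case 2: $q'>X^{1.02}$.} Put $H=X^{0.02}$. Then $H\le q^\eta$, because $1.02\,\eta/4.2>0.021$. For each $0\le n_0<q$, the points $w+n\alpha$ with $0\le n\le X$ and $n\equiv n_0\pmod q$ form a progression with step $\|q\alpha\|>X^{-5}$. It lies in an arc of length at most $X/(qq')\le1/(qH)$. By Lemma~\ref{orbit}, only $O(q^\alpha H^{\alpha-1})$ of these progressions contain a solution of \eqref{near}. By (K2), each contains $O((X/q)^\alpha)$ solutions. The count is therefore $\ll X^{\alpha-0.02(1-\alpha)}\le X^{0.624}$.\bsq

\paragraph{Remark.}
The weaker bound $q'\ll q^{13.3}$ of \cite[Lemma 2.2]{La} allows $H=X^{0.006}$ in Case 2. This gives the exponent $0.629$, which is still below $\alpha$.

\section{$3$-Adic Dynamical System: Proofs}

Once the last $j$ digits of $\lambda2^n$ are fixed, the next $j$ digits are an affine function of $n$. This linearization also underlies \cite{Yu}. We use it differently: four solutions with the same last $j$ digits force those digits onto a slice of a Cantor set in $\ZZ_3^4$, and the slice depends only on the differences of the four exponents. There are few possible differences, and by Theorem~\ref{slice} the slices are small.

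We start with an observation valid for any digit set $D$ and any $\ZZ_3$-linear map $Q$. Let $z'\in D^n$ and $z''\in D^m$.
\begin{itemize}
\item[($*$)] The value $Q\langle z'z''\rangle\bmod3^{n+m}$ determines $Q\langle z'\rangle\bmod3^n$. Together with $z'$, it also determines $Q\langle z''\rangle\bmod3^m$.
\end{itemize}
Hence $M_{n+m}(u)\le M_n(u)M_m(u)$. Note also that $M_n(u)$ depends only on $u\bmod3^n$.

In the rest of this section $d=3$ and
$$D=\{0,1\}\times\big(\{0,1\}^3\cup\{0,-1\}^3\big),\qquad|D|=30,\qquad g=\log_3|D|-3=\log_3\tfrac{10}9.$$
Fix $0<\epsilon<1$. Call a quadruple $(b_0,\dots,b_3)$ of distinct $3$-adic integers {\em $L$-good} if
$$(b_1-b_0,\ b_2-b_0,\ b_3-b_0)=3^wu$$
for some $w\ge0$ and $u\in\ZZ_3^3$ such that $M_l(u)\le3^{(g+\epsilon)l}$ for some $1\le l\le L$. In that case
\begin{equation}\label{good}
M_n(u)\le30^L\,3^{(g+\epsilon)n}\quad\mbox{for all }n.
\end{equation}

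\begin{lemma}\label{quad}
There is an $L=L(\epsilon)$ with the following property. If $m\ge L$, then every set $B\subset\ZZ_3$ of at least $3^{\epsilon m}$ elements, distinct modulo $3^m$, contains an $L$-good quadruple.
\end{lemma}

\paragraph{Proof.}
Suppose that for each $L$ there is a counterexample $B$, with some $m\ge L$. Among the residue classes $I$ modulo $3^w$, $0\le w\le m$, choose one maximizing $3^{\epsilon w/2}|B\cap I|$. Comparison with $w=0$ gives $3^{m-w}\ge|B\cap I|\ge3^{\epsilon m/2}$, so $m-w\to\infty$ with $L$. Map $I$ onto $\ZZ_3$ by a translation followed by division by $3^w$. Let $\sigma_L$ be the uniform measure on the image of $B\cap I$. By maximality, $\sigma_L$ gives mass at most $3^{-\epsilon t/2}$ to each class modulo $3^t$, for $t\le m-w$. A weak limit point $\sigma$ of the $\sigma_L$ has this property for all $t$.

Choose $b_0,\dots,b_3$ independently according to $\sigma$, and put $u_i=b_i-b_0$. Let $a\in\ZZ^4$ have $a_k\ne0$ for some $k\ge1$. Given the other $b_i$, the inequality $|a_0+\sum a_iu_i|_3\le r$ confines $b_k$ to a ball of radius $r\|a\|$. So it has probability at most $(r\|a\|)^{\epsilon/2}$. In particular the form is almost surely nonzero. Taking $r=\|a\|^{-1-10/\epsilon}$ and applying Borel--Cantelli shows that $u$ is almost surely Diophantine.

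Fix such $b_i$ in the support of $\sigma$. By Theorem~\ref{slice} there is an $l$ for which $M_l(u)\le3^{(g+\epsilon)l}$ and the $b_i$ are distinct modulo $3^l$. For some $L\ge l$, all four classes $b_i\bmod3^l$ have positive $\sigma_L$-measure. The corresponding set $B$ then contains an $L$-good quadruple, a contradiction.\bsq

\paragraph{Proof of Theorem~\ref{adic}.}
Dividing by a power of $3$, we may assume that $\lambda$ is a unit. Put $m=\lfloor(\alpha-g)j/3\rfloor$ and $T=2\cdot3^{j-1}$, where $j$ is least such that $3^mT>X$. We may assume $X$ is large.

The order of $2$ modulo $3^j$ is $T$, and $2^T=1+3^j\theta$ with $\theta$ a unit. Write $n=a+Tb$ with $0\le a<T$ and $0\le b<3^m$. If $\lambda2^n$ omits the digit $2$, then $\lambda2^a\equiv c\pmod{3^j}$ for a unit $c\in C_j$, and $c$ determines $a$. Writing $\lambda2^a=c+3^j\phi_c$, we have
$$\lambda2^n\equiv c+3^j(\phi_c+c\theta b)\pmod{3^{2j}}.$$
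Therefore $\tilde N_\lambda(X)\le\sum_c|B_c|$, where
$$B_c=\{0\le b<3^m:\ (\phi_c+c\theta b)\bmod3^j\in C_j\}.$$

Take $L$ from Lemma~\ref{quad} and put $Y=\lceil3^{\epsilon m}\rceil$. A {\em pattern} of $c$ is a vector $(b_i-b_0)_{1\le i\le3}$, where $b_0,\dots,b_3\in B_c$ and $(\theta b_0,\dots,\theta b_3)$ is $L$-good. Let $p(c)$ be the number of patterns of $c$.

Suppose $|B_c|\ge Y$. By Lemma~\ref{quad}, every $Y$-element subset of $B_c$ contains such a quadruple. A given quadruple lies in a proportion at most $(Y/|B_c|)^4$ of these subsets, so there are at least $(|B_c|/Y)^4$ quadruples. At most $|B_c|$ of them share a pattern. Thus in all cases
\begin{equation}\label{rich}
|B_c|\le Y+Y^4p(c).
\end{equation}

Now fix a pattern $v$, and write $\theta v=3^wu$ with $u$ satisfying \eqref{good}. Here $w<m$, and there are $O(27^{m-w})$ possible $v$ for each $w$. Suppose $v$ is a pattern of $c$, and let $y_i\in C_j$ be the residue of $\phi_c+c\theta b_i$. Then
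$$y_i-y_0\equiv3^wu_ic\pmod{3^j},\qquad i=1,2,3.$$
In particular the $y_i$ share their last $w$ digits. Let $c_t$ and $y_{i,t}$ be the coefficients of $3^t$ in $c$ and $y_i$. The vectors
$$z_t=(c_t,\ y_{1,t+w}-y_{0,t+w},\ y_{2,t+w}-y_{0,t+w},\ y_{3,t+w}-y_{0,t+w}),\qquad0\le t<j-w,$$
lie in $D$, and they form a word with $P_u\langle z\rangle\equiv0\pmod{3^{j-w}}$. So $v$ is a pattern of at most $2^wM_{j-w}(u)$ values of $c$. By \eqref{good},
$$\sum_cp(c)\ll_\epsilon\sum_{w<m}27^{m-w}\,2^w\,3^{(g+\epsilon)j}\ll3^{3m+(g+\epsilon)j}\le3^{(\alpha+\epsilon)j}.$$
With \eqref{rich} this gives $\tilde N_\lambda(X)\ll_\epsilon3^{(\alpha+5\epsilon)j}$. The theorem follows, since $3^{j(3+\alpha-g)/3}\ll X$ and $3\alpha/(3+\alpha-g)=\beta$.\bsq

\section{Slices of $3$-Adic Cantor Sets: Proofs}

We turn large slices into a stationary process. This idea goes back to Furstenberg, and is used in this way by Austin \cite{Au}. We then compute the dimension of a projection of the process. On the real line such dimensions were found by Jordan and Rapaport \cite{JoR}. Our argument follows Hochman's strategy \cite{Ho1} of dividing out directions in which a measure is saturated. In $\ZZ_3$, a direct argument with mutual information takes the place of his inverse theorem.

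Entropy $\HH$ and mutual information $\II$ are taken to base $3$. We write $A[n]$ for $A\bmod3^n$. For a linear map $Q:\ZZ_3^{d+1}\to\ZZ_3^r$ and a random word $z\in D^n$ with law $\rho$, put
$$S(Q,\rho)=\HH\big(z\mid Q\langle z\rangle[n]\big).$$
This is continuous and concave in $\rho$, and $S(0,\rho)=\HH(\rho)$.

\begin{lemma}\label{avg}
Let $\rho$ be a law on $D^L$ and let $l\le L$. Let $\rho^{(l)}$ be the average of the laws of the $L-l+1$ subwords of length $l$. Then
$$S(Q,\rho)\le\frac Ll\,S(Q,\rho^{(l)})+2l\log_3|D|.$$
\end{lemma}

\paragraph{Proof.}
Cut the word into a prefix of length $i<l$, blocks of length $l$, and a suffix of length less than $l$. By the chain rule and ($*$), $S(Q,\rho)$ is at most $2l\log_3|D|$ plus the sum of $S(Q,\cdot)$ over the laws of the blocks. Average over $i$ and use concavity.\bsq

Let $z_0,z_1,\dots$ be a stationary process in $D$, with entropy rate $h$. Let $S_n(Q)$ be the value of $S(Q,\cdot)$ at the law of $z_0\cdots z_{n-1}$. By ($*$) it is subadditive in $n$, so we may define
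$$s(Q)=\lim\frac{S_n(Q)}n,\qquad\delta(Q)=h-s(Q)=\lim\frac1n\HH\big(Q\langle z_0\cdots z_{n-1}\rangle[n]\big).$$
Call $w\in\ZZ_3^r$ {\em primitive} if $w\not\equiv0\pmod3$. For such $w$, let $Q_w$ be $Q$ followed by the quotient map to $\ZZ_3^r/\ZZ_3w\cong\ZZ_3^{r-1}$. On words of length $l$, the function $S(Q_w,\cdot)$ depends only on $w[l]$.

\begin{lemma}\label{sat}
Let the process be ergodic, and let $R\ge2$ be an integer. Put $A=Q\langle z_0\cdots z_{n-1}\rangle$. Suppose that for some $c>0$ and infinitely many $n$,
\begin{equation}\label{tail}
\HH\big(A[Rn]\mid A[n]\big)\ge cn.
\end{equation}
Then $\delta(Q)\ge\delta(Q_w)+1$ for some primitive $w$.
\end{lemma}

\paragraph{Proof.}
The sequence $\max_wS_l(Q_w)$ is subadditive. Let $s^*$ be its growth rate. The sets of primitive $w$ with $S_{2^i}(Q_w)\ge2^is^*$ are compact, nonempty and decreasing in $i$. So $s(Q_w)=s^*$ for some $w$. Put $\delta=\delta(Q)$ and $\delta^*=h-s^*$. We must show that $\delta\ge\delta^*+1$.

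Let $\rho_m$ be the conditional law of $z_m\cdots z_{m+L-1}$ given $z_0\cdots z_{m-1}$.

\medskip
{\bf Claim 1.} {\em Let $\epsilon>0$. With probability tending to $1$ as $L\to\infty$, uniformly in $m$,}
$$S(Q,\rho_m)\le(s(Q)+\epsilon)L,\qquad\max_wS(Q_w,\rho_m)\le(s^*+\epsilon)L,\qquad\HH(\rho_m)\ge(h-\epsilon)L.$$

The law $\rho_m^{(l)}$ is a conditional expectation of the empirical distribution of subwords of length $l$. By the mean ergodic theorem it tends in $L^1$ to the law of $z_0\cdots z_{l-1}$, uniformly in $m$. For fixed $l$ there are only finitely many functions $S(Q_w,\cdot)$. Lemma~\ref{avg}, with $l$ large and fixed, now gives the first two bounds. For every $\epsilon'>0$ it also gives $\HH(\rho_m)\le(h+\epsilon')L$ with probability tending to $1$. Since $\HH(\rho_m)/L$ is bounded and has mean at least $h$, the third bound follows.

\medskip
Now fix $L$, and let $n\to\infty$ through values satisfying \eqref{tail}. Put $N=Rn$ and $B=Q\sum_{i\ge n}3^iz_i$. Let $\sG_m$ be the partition determined by $(A[m],B[m])$. For $m\ge n$ it depends only on $z_0\cdots z_{m-1}$. Choose $m$ uniformly in $[n,N-L]$, and then choose an atom $G$ of $\sG_m$ according to its probability. Let $a,b\in(\ZZ/3^L\ZZ)^r$ be the blocks of digits of $A$ and $B$ in positions $m,\dots,m+L-1$. Define functions of $(m,G)$ by
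$$f=\HH(b\mid G),\qquad f^*=\min_{w\ \rm primitive}\HH(b\bmod w\mid G).$$

{\bf Claim 2.} {\em There are numbers $\eta_L\to0$, independent of $n$, such that}
$$\EE\big(f-f^*-(\delta-\delta^*)L\big)_+\le2\eta_LL+o(1).$$

Given $z_0\cdots z_{m-1}$, the block $b$ is a fixed translate of $Q\langle z_m\cdots z_{m+L-1}\rangle[L]$. By concavity of entropy,
$$f\ge\EE\big[\HH(\rho_m)-S(Q,\rho_m)\mid G\big],\qquad
f^*\ge\EE\big[\HH(\rho_m)-\max_wS(Q_w,\rho_m)\mid G\big].$$
By Claim 1, both $\EE(\delta L-f)_+$ and $\EE(\delta^*L-f^*)_+$ are at most $\eta_LL$, with $\eta_L\to0$. On the other hand, $\EE f$ is at most the average of $\HH(B[m+L])-\HH(B[m])$. The sum telescopes, and $\HH(B[N])=\delta(N-n)+o(n)$, so $\EE f\le\delta L+o(1)$. Hence $\EE(f-\delta L)_+\le\eta_LL+o(1)$, and the claim follows.

\medskip
{\bf Claim 3.} {\em Both $\EE\,\II(a;b\mid G)$ and $\EE\,\II(a;a+b\mid G)$ tend to $0$.}
\medskip

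Put $C=A+B$. By stationarity,
\begin{equation}\label{indep}
\II(A[N];B[N])\le\II(z_0\cdots z_{n-1};\,z_n\cdots z_{N-1})=o(n).
\end{equation}
Consequently
$$\II(A[N];C[N])=\HH(C[N])-\HH(B[N]\mid A[N])=\delta N-\delta(N-n)+o(n).$$
Since $C[n]=A[n]$, we also have $\II(A[n];C[n])=\delta n+o(n)$. So for both $Y=B$ and $Y=C$, the nondecreasing function $J(m)=\II(A[m];Y[m])$ satisfies $J(N)-J(n)=o(n)$. In both cases the pair $(A[m],Y[m])$ generates $\sG_m$, and the chain rule gives
$$\II\big(A[m+L];Y[m+L]\mid\sG_m\big)\le J(m+L)-J(m).$$
The average of the right side over $m$ is $o(1)$. On $G$, the digit block of $C$ is $a+b$ plus a constant carry. This proves the claim.

\medskip
{\bf Claim 4.} {\em There is a $p>0$, independent of $L$, such that $f\ge f^*+L-o(1)$ with probability at least $p-o(1)$.}
\medskip

By \eqref{tail} and \eqref{indep},
$$\sum_{m=n}^{N-1}\HH(A[m+1]\mid\sG_m)\ge\HH\big(A[N]\mid A[n],B[N]\big)\ge cn-o(n).$$
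So $\HH(a\bmod3\mid G)$, which is at most $r$, has mean at least $c/R$ for large $n$. With probability at least $p=c/(2Rr)$ it is at least $c/(2R)$. In that event $a$ takes two values $a',a''$, distinct modulo $3$, whose conditional probabilities are bounded below independently of $n$.

Apply Claim 3 and Pinsker's inequality, and condition on $a=a'$ or $a=a''$. Outside a set of $(m,G)$ of probability $o(1)$, we find that on $G$ the laws of $a'+b$ and $a''+b$ are both within $o(1)$ of the law of $a+b$. So the law of $b$ changes by $o(1)$ under translation by $w=a''-a'$. As $L$ is fixed, this law is within $o(1)$ of its average over the group generated by $w$. That group has order $3^L$, so the averaged law has entropy $\HH(b\bmod w\mid G)+L$. This proves the claim.

\medskip
Claims 2 and 4 give $p\,(1-\delta+\delta^*)\le2\eta_L$. Let $L\to\infty$.\bsq

\paragraph{Proof of Theorem~\ref{slice}.}
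The limit $\gamma$ exists by submultiplicativity, and we may assume $\gamma>0$. Let $\rho$ be uniform on a set of $M_L(u)$ words with a common value of $P_u\langle z\rangle[L]$. Then $S(P_u,\rho)\ge\gamma L$. Along a subsequence of $L$, the laws $\rho^{(l)}$ converge for every $l$ to the marginals of a stationary process. By Lemma~\ref{avg}, this process has $s(P_u)\ge\gamma$.

In its ergodic decomposition, $h$ is the average of the entropy rates of the components. By concavity, $\delta(P_u)$ is at least the corresponding average. So some ergodic component has $s(P_u)\ge\gamma$, and we work with that component.

Choose the least $r$ for which there is a linear surjection $\Pi:\ZZ_3^d\to\ZZ_3^r$ with
$$\delta(P_u)\ge\delta(\Pi P_u)+d-r.$$
If $r=0$, then $\gamma\le h-d\le\log_3|D|-d$, as required. We assume $r\ge1$ and derive a contradiction.

Put $Q=\Pi P_u$, and let $\Lambda$ be its first coordinate, a surjective linear form. By the minimality of $r$ and Lemma~\ref{sat}, $\HH(A[Rn]\mid A[n])=o(n)$ for each fixed $R$. Since $A[n]$ is a function of $P_u\langle z\rangle[n]$, where $z=z_0\cdots z_{n-1}$, we get
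$$\HH\big(z\mid P_u\langle z\rangle[n],\ A[Rn]\big)\ge\gamma n-o(n).$$
For all large $n$, therefore, more than $3^{\gamma n/2}$ words share the values of $P_u\langle z\rangle[n]$ and $\Lambda\langle z\rangle[Rn]$. Their vectors $\langle z\rangle$ are distinct modulo $3^n$, and hence so are the zeroth coordinates of these vectors. The difference of a suitable pair is a vector $y\in\ZZ^{d+1}$ with
\begin{equation}\label{vec}
\|y\|\le c_D3^n,\quad P_uy\equiv0\ (\bmod\ 3^n),\quad\Lambda y\equiv0\ (\bmod\ 3^{Rn}),\quad3^{n-\lfloor\gamma n/2\rfloor}\nmid y_0,
\end{equation}
where $c_D$ depends only on $D$.

Let $\kappa$ be a Diophantine exponent for $u$, and fix an integer $k>\max(d+1,2\kappa d/\gamma)$. For large $n$ put $n_i=k^in$. For $0\le i\le d+1$, let $W_i$ be the rational span of
$$\{y\in\ZZ^{d+1}:\ \|y\|\le c_D3^{n_i},\ \Lambda y\equiv0\ (\bmod\ 3^{n_{d+2}})\}.$$
The determinant of $d+1$ such vectors is divisible by $3^{n_{d+2}}$ and is $O(3^{(d+1)n_{d+1}})$, so it vanishes. Thus $W_0\subset\dots\subset W_{d+1}$ all have dimension at most $d$, and $W_i=W_{i+1}$ for some $i$. By Cramer's rule there is a nonzero $a\in\ZZ^{d+1}$ orthogonal to $W_i$ with $\|a\|\ll3^{dn_i}$.

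Take $y$ as in \eqref{vec}, with $n_{i+1}$ in place of $n$ and $R=k^{d+2}$. Then $y\in W_{i+1}=W_i$, so
$$0=a\cdot y\equiv y_0(a_0+a_1u_1+\dots+a_du_d)\pmod{3^{n_{i+1}}}.$$
It follows that
$$3^{-\kappa dn_i}\ll|a_0+a_1u_1+\dots+a_du_d|_3\ll3^{-\gamma kn_i/2}.$$
By the choice of $k$ this is false for large $n$.\bsq

\section{Exceptional Sets: Proofs}

For Bernoulli measures, $\hat\mu$ is an infinite product, and its decay along $q^n$ comes from the many digit changes of $q^n$ in base $p$; compare Senge and Straus \cite{SS}. We show that an approximate product formula holds for any invariant measure, after conditioning on the past. Conditional measures of this kind are also the basis of Hochman's proof \cite{Ho2} of Host's equidistribution theorem.

Let $\mu$ be as in Theorem~\ref{meas}. Extend the base $p$ digits of a $\mu$-random point to a stationary ergodic process $(d_i)_{i\in\ZZ}$. Let $\sF_k$ be the $\sigma$-algebra generated by the $d_i$ with $i\le k$, and put
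$$X_k=\sum_{i>k}d_ip^{-i}\in[0,p^{-k}].$$
Let $\mu_k$ be the conditional law of $p^kX_k$ given $\sF_k$. The $\mu_k$ form a stationary sequence of random measures on $[0,1]$. For $k\le t$ the difference $X_k-X_t$ is $\sF_t$-measurable, so for real $\xi$,
\begin{equation}\label{cond}
\big|\EE[e(\xi X_k)\mid\sF_t]\big|=|\hat\mu_t(\xi p^{-t})|.
\end{equation}

The conditional probability of the observed digits $d_1\cdots d_n$ given $\sF_0$ is $\prod_{i=1}^n{\mathbb P}(d_i\mid\sF_{i-1})$. As the entropy is positive, this tends to $0$ almost surely by the ergodic theorem. So $\mu_k$ is almost surely non-atomic. A probability measure whose Fourier transform has modulus $1$ at some $u\ne0$ is supported on a countable set. By compactness, therefore,
$$W_k:=\max_{1\le|u|\le p}|\hat\mu_k(u)|<1\quad\mbox{almost surely}.$$

Say that a sequence of integers $M_i$ has {\em depth $r$} if
\begin{equation}\label{depth}
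M_i=u_1p^{k_1}+\dots+u_rp^{k_r}+o(p^{k_r})\qquad(i\to\infty).
\end{equation}
Here the $u_s$ are fixed real numbers with $1\le|u_s|\le p$, and the $k_s=k_s(i)$ are integers with $k_s-k_{s+1}\to\infty$. It is essential that the $u_s$ may be irrational and the $k_s$ may be negative.

\begin{lemma}\label{prod}
If $M_i$ has depth $r$, then $\limsup_i|\hat\mu(M_i)|\le\EE\,W_0^r$.
\end{lemma}

\paragraph{Proof.}
Put $A_L(u)=\EE|\hat\mu_0(up^L)|^2$ for $L\ge0$. If $f=e(up^{k'}X_k)$ and $k\le k'-L$, then \eqref{cond} gives $\|\EE[f\mid\sF_{k'-L}]\|_2^2=A_L(u)$. So $A_L(u)$ decreases to a limit $A_\infty(u)$, and by orthogonality
\begin{equation}\label{stab}
\big\|\EE[f\mid\sF_{k'-L}]-\EE[f\mid\sF_k]\big\|_2\le\epsilon_L(u):=\big(A_L(u)-A_\infty(u)\big)^{1/2}.
\end{equation}

Now take $k=k_r$ and $f_s=e(u_sp^{k_s}X_k)$. The difference $X_0-X_k$ is $\sF_k$-measurable if $k\ge0$, and is an integer if $k<0$. In either case, by \eqref{depth},
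\begin{equation}\label{start}
|\hat\mu(M_i)|\le\EE\big|\EE[e(M_iX_k)\mid\sF_k]\big|=\EE\big|\EE[f_1\cdots f_r\mid\sF_k]\big|+o(1).
\end{equation}

Fix $L$ and $s<r$, and put $t=k_s-L$. Then $t\ge k$ for large $i$. Replacing $X_k$ by $X_k-X_t$ changes $f_{s+1}\cdots f_r$ by $O(p^{k_{s+1}-t})=o(1)$ and makes it $\sF_t$-measurable. Conditioning first on $\sF_t$ and then using \eqref{stab}, we get
$$\big\|\EE[f_s\cdots f_r\mid\sF_k]-\EE[f_s\mid\sF_k]\,\EE[f_{s+1}\cdots f_r\mid\sF_k]\big\|_1\le\epsilon_L(u_s)+o(1).$$
So the right side of \eqref{start} is at most
$$\EE\prod_{s=1}^r\big|\EE[f_s\mid\sF_k]\big|+\sum_{s<r}\epsilon_L(u_s)+o(1).$$
By \eqref{cond} with $t=k_s$, we have $|\EE[f_s\mid\sF_k]|\le\EE[W_{k_s}\mid\sF_k]$. The inequalities of H\"older and Jensen bound the expectation of the product by $\EE\,W_0^r$. Let $i\to\infty$ and then $L\to\infty$.\bsq

We use the following form of the $S$-unit theorem \cite[Theorem 1.1]{ESS}. If $c_1,\dots,c_s$ are nonzero complex numbers and $\Gamma\subset{\mathbb C}^*$ is a finitely generated group, then $c_1x_1+\dots+c_sx_s=1$ has only finitely many solutions in $\Gamma^s$ with no vanishing subsum.

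\begin{lemma}\label{deep}
Let $m\ne0$ be an integer and let $0\le n_1<n_2<\cdots$. For every $r\ge1$, the sequence $M_i=mq^{n_i}$ has a subsequence of depth $r$.
\end{lemma}

\paragraph{Proof.}
Suppose $s\ge0$ terms of the expansion have been found, and put $R_i=M_i-\sum_{t\le s}u_tp^{k_t}$. We claim that $R_i\ne0$ for large $i$. This is clear if $s=0$. If $s\ge1$, then $R_i=0$ says that
$$\sum_{t\le s}\frac{u_t}m\,p^{k_t}q^{-n_i}=1.$$
For large $i$ no subsum vanishes, since the gaps between the $k_t$ tend to infinity. The numbers $p^{k_1}q^{-n_i}$ are distinct, by multiplicative independence. The $S$-unit theorem now proves the claim.

Define $k_{s+1}$ by $1\le|R_i|p^{-k_{s+1}}<p$, and pass to a subsequence on which $R_ip^{-k_{s+1}}$ has a limit $u_{s+1}$. If $s\ge1$, then $R_i=o(p^{k_s})$, so $k_s-k_{s+1}\to\infty$. This gives $s+1$ terms.\bsq

\paragraph{Proof of Theorem~\ref{meas}.}
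Suppose that $|\hat\mu(mq^{n_i})|\ge c>0$ for some $m\ne0$ and some $n_1<n_2<\cdots$. Lemmas~\ref{prod} and \ref{deep} give $c\le\EE\,W_0^r$ for every $r$. This is impossible, since $W_0<1$ almost surely. So the Fourier coefficient of $T_q^n\mu$ at each $m\ne0$ tends to $0$.\bsq

\paragraph{Proof of Theorem~\ref{exc}.}
Let $P$ be the omitted block. Appending a digit to $P$ only enlarges the exceptional sets, so we may assume that $P$ ends in a nonzero digit. Let $Z\subset\RR/\ZZ$ be the set of points having a ternary expansion that omits $P$. It is closed, $T_3$-invariant and Lebesgue null. For a set $I$ of exponents, put
$$Y_I=\{x\in\RR/\ZZ:\ 2^nx\in Z\mbox{ for all }n\in I\}.$$
The ternary expansions of the points of $Y_I$ form a subshift. Let $w_k(I)$ be its number of words of length $k$, which is submultiplicative in $k$.

If $I$ is infinite, this subshift has entropy zero. Otherwise, by the variational principle, $Y_I$ carries an ergodic $T_3$-invariant measure $\mu$ of positive entropy. Then $T_2^n\mu$ is supported on $Z$ for all $n\in I$, contrary to Theorem~\ref{meas}.

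Fix $\epsilon>0$. Call a finite set $J$ of exponents {\em thin} if $w_k(J)\le3^{\epsilon k}$ for some $k\ge1$. In that case $w_k(J)\ll_J3^{\epsilon k}$ for all $k$. Every infinite $I$ contains a thin set. Indeed $w_k(I)\le3^{\epsilon k}$ for some $k$, and by compactness $w_k(J)=w_k(I)$ for some finite $J\subset I$. Thus each exceptional set is covered by the countably many sets
$$E_J=\{\lambda:\ \lambda2^n\mbox{ omits }P\mbox{ for all }n\in J\},\qquad J\mbox{ thin}.$$

In the real case, $\lambda\in E_J$ implies $\lambda\bmod1\in Y_J$. So bounded parts of $E_J$ have upper box dimension at most $\epsilon$.

In the $3$-adic case, let $\lambda\in E_J$ and let $\lambda_k\in[0,3^k)$ be its residue modulo $3^k$. The expansion of $2^n\lambda_k/3^k\bmod1$ consists of the last $k$ digits of $\lambda2^n$, followed by zeros. Hence $\lambda_k/3^k\in Y_J$. So $E_J$ meets at most $w_k(J)$ classes modulo $3^k$, and again has upper box dimension at most $\epsilon$.

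Both exceptional sets therefore have packing dimension at most $\epsilon$, for every $\epsilon>0$.\bsq

\section{Concluding Remarks}

We have not proved the conjecture of Erd\H{o}s, nor the weaker bound $N_1(X)\ll_\epsilon X^\epsilon$. The argument of \S3 shows that a residue class of exponents contains few solutions on average, but it cannot show that a class contains none. Because it uses compactness, it also gives no value for the implied constant. The proof of Theorem~\ref{exc} gives no uniform bound on the size of a thin set. It therefore leaves open the question, discussed in \cite{ABL}, of whether the dimension of the set of $\lambda\in\ZZ_3$ with at least $k$ iterates omitting the digit $2$ tends to $0$ with $k$.

Another conjecture of Furstenberg (see \cite{Ly,BG}) says that $T_q^nY$ tends to $\RR/\ZZ$ in the Hausdorff metric, for every infinite closed $T_p$-invariant set $Y$. For $Y$ of positive dimension this was known along a set of $n$ of density one \cite{JR,Sc}. Theorem~\ref{meas} proves the conjecture for all such $Y$, since they carry ergodic measures of positive entropy. The finiteness conjecture of Erd\H{o}s would follow from the zero-dimensional case $Y=\{0\}\cup\{3^{-k}:k\ge1\}$, because $T_2^nY\subset[0,\frac12]$ whenever $2^n$ omits the digit $2$.

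\end{document}
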